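# Every normed space contains a polynomially large equilateral set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-dimensional real normed space contains at least $c\,n^{1/24}$ points at pairwise distance exactly $1$, where $c>0$ is absolute. The previous general bound was $\exp(c\sqrt{\log n})$. The distances can in fact be prescribed arbitrarily within an interval of length $c/\sqrt n$.

## 1. Introduction

A subset of a real normed space $X$ is *equilateral* if any two of its points are at distance $1$. Let $e(X)$ be the largest size of such a set. Petty [11] conjectured in 1971 that $e(X)\ge n+1$ whenever $\dim X=n$.

### Previous results

The conjecture is elementary for $n\le2$. It was proved for $n=3$ by Petty [11] and for $n=4$ by Makeev [9]. The case $n=5$ was settled in 2026 by Yang [15] and, independently, by Chalmers (see [15]). The conjecture also holds for special classes, including spaces close to $\ell_2^n$ [3, 4], spaces close to $\ell_\infty^n$ [14], and permutation-invariant norms [7]. See [13, Section 3] for a survey.

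Much less is known for arbitrary norms in high dimension. Brass [3] and Dekster [4] used Dvoretzky's theorem to show that $e(X)$ tends to infinity with $n$. Swanepoel and Villa [14] used the Alon–Milman theorem [1] to obtain
$$e(X)\ge \exp\big(c\sqrt{\log n}\big).$$
To my knowledge this has been the best general bound since 2008, and no bound of the form $n^c$ was known. The recent polynomial Dvoretzky theorem of Klartag and Moshe [6], inserted into the Brass–Dekster argument, gives only order $\log n/\log\log n$.

### New results

**Theorem.** There is an absolute constant $n_0$ such that every real normed space $X$ of dimension $n\ge n_0$ satisfies
$$e(X)\ge \tfrac15\,n^{1/24}.$$
More generally, let $m\le\lceil n^{1/24}/5\rceil$, and choose any numbers
$$t_{ij}\in\Big[1,\;1+\frac1{20\sqrt n}\Big]\qquad(1\le i<j\le m).$$
Then there are $p_1,\dots,p_m\in X$ with $\|p_i-p_j\|=t_{ij}$ for all $i<j$.

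This settles the question of whether the equilateral number grows at least polynomially with the dimension. It does not prove Petty's conjectured value $n+1$, and the exponent $1/24$ is not optimized.

**Corollary.** There are absolute constants $c,C>0$ such that:

1. Every convex body in $\mathbb R^n$ has at least $cn^{1/24}$ pairwise touching translates.
2. Every $m$-point metric space with nonzero distances in $[1,1+cm^{-12}]$ embeds isometrically in every normed space of dimension at least $Cm^{24}$.

*Proof.* Translates $Q+p$ and $Q+p'$ touch exactly when $p-p'\in\partial(Q-Q)$. So (1) follows by using the norm with unit ball $Q-Q$, and decreasing $c$ to cover $n<n_0$. For (2), apply the theorem to a subspace of dimension $\max\{n_0,(5m)^{24}\}$. ∎

### The idea

The starting point is the use of *independence* by Dewar, Kastis, Kitson and Sims [5, Section 4]. They study the measurement map
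$$(p_i)\longmapsto(\|p_i-p_j\|)_{i<j}.$$
They show that every normed space of dimension at least $m-1$ contains an $m$-point configuration whose edge lengths can be varied independently. Hence the image of the measurement map has nonempty interior. Their construction places each new point very close to the preceding one, and gives no control of the location or size of this open set.

We prove a quantitative form of independence near a *random* configuration. Each edge receives its own motion, which carries that edge across the unit sphere and has almost no effect on the other edges. There are three steps.

1. We choose a Euclidean structure in which the normal directions of the unit ball, seen from a Gaussian point, are evenly spread (Lemma 1).
2. We split the motion of an edge between its endpoints. The motion of each endpoint remains well spread even after conditioning on that endpoint (Lemma 2).
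3. We show that many independent, well-spread motions barely change a convex Lipschitz function at a Gaussian point, uniformly over their amplitudes (Lemma 3).

A fixed-point argument then makes the distances exact, as in [3, 4, 14]. A topological choice of position that balances the partial derivatives of a norm, related to step 1, appears in work of Paouris, Tikhomirov and Valettas [10].

## 2. Preliminaries

We write $|\cdot|$ for the Euclidean norm and $\preceq$ for the positive semidefinite order. Throughout, $n\ge2$, the vectors $x,y$ are independent standard Gaussian vectors in $\mathbb R^n$, and $z=x-y$. The letters $\xi,\zeta$ denote deterministic points.

We use three standard facts.

**(A) Gaussian concentration** [2, Theorems 3.20 and 5.6]. If $h$ is an $L$-Lipschitz function of a standard Gaussian vector, then $\operatorname{Var}h\le L^2$. For $t\ge0$, each of the events $h-\mathbb Eh>t$ and $h-\mathbb Eh<-t$ has probability at most $e^{-t^2/(2L^2)}$.

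**(B) Convex functions** [12, Theorems 10.8, 24.5 and 25.5]. A finite convex function on $\mathbb R^n$ is differentiable almost everywhere. If finite convex functions $h_k$ converge pointwise to a finite function $h$, the convergence is locally uniform. Moreover, $\nabla h_k\to\nabla h$ at each point where all these functions are differentiable.

We set $\nabla h=0$ where $h$ is not differentiable. Then $\nabla h$ is Borel, and it is odd if $h$ is even.

**(C) Poincaré–Miranda theorem** [8]. Let $E$ be finite and let $\psi:[0,1]^E\to\mathbb R^E$ be continuous. Suppose that, for each $e\in E$, we have $\psi_e(s)\le0$ when $s_e=0$ and $\psi_e(s)\ge0$ when $s_e=1$. Then $\psi$ has a zero.

### Two distance functions

Let $N$ be a nonzero seminorm on $\mathbb R^n$ and let $K=\{N\le1\}$. The signed Euclidean distance to $\partial K$ is
$$F(\xi)=\operatorname{dist}(\xi,\{N\le1\})-\operatorname{dist}(\xi,\{N\ge1\}).$$
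It has the same sign as $N(\xi)-1$. If $h_K$ is the support function of $K$, which may take the value $+\infty$, then
$$F(\xi)=\sup_{|v|=1}\big(\langle v,\xi\rangle-h_K(v)\big).\tag{1}$$
For $\xi\notin K$, this follows by separating $\xi$ from $K$ at the nearest point. For $\xi\in K$, it holds because the ball of radius $\rho$ about $\xi$ lies in $K$ exactly when $\langle v,\xi\rangle+\rho\le h_K(v)$ for all unit $v$.

Thus $F$ is even, convex and $1$-Lipschitz. Also $|\nabla F|=1$ almost everywhere, since off $\partial K$ the function $|F|$ decreases at unit speed towards a nearest boundary point.

When $F(0)<-1$, we also define
$$K'=\{F\le-1\},\qquad G(\xi)=\operatorname{dist}(\xi,K').$$
The function $G$ is even, convex and $1$-Lipschitz, and it is differentiable outside $K'$. If $\pi$ is the nearest-point projection onto $K'$, then for every $\xi$,
$$\xi-\pi(\xi)=G(\xi)\nabla G(\xi),\qquad F(\xi)\le G(\xi)-1.\tag{2}$$

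## 3. Choosing the Euclidean structure

**Lemma 1.** Every $n$-dimensional normed space is linearly isometric to a space $(\mathbb R^n,N)$ for which $\mathbb EF(z)=-3$ and
$$\mathbb E\big[\nabla F(z)\nabla F(z)^{\mathsf T}+\nabla G(z)\nabla G(z)^{\mathsf T}\big]\preceq\frac2n I.$$

Here $G$ is defined because Jensen's inequality gives $F(0)\le\mathbb EF(z)=-3$.

*Proof.* We first record a continuity principle. Suppose finite convex functions $h_k$ converge pointwise to a finite function $h$ that takes both positive and negative values. Then, for every $\xi$,
$$\operatorname{dist}(\xi,\{h_k\le0\})\to\operatorname{dist}(\xi,\{h\le0\}),\qquad
\operatorname{dist}(\xi,\{h_k\ge0\})\to\operatorname{dist}(\xi,\{h\ge0\}).\tag{3}$$
Indeed, moving towards or away from a point where $h<0$ shows that $\{h<0\}$ is dense in $\{h\le0\}$ and that $\{h>0\}$ is dense in $\{h\ge0\}$. This bounds the upper limits in (3). Local uniform convergence, applied to a convergent subsequence of nearest points, bounds the lower limits.

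Identify the given space with $(\mathbb R^n,\|\cdot\|)$. Let $\mathcal S$ be the compact convex set of symmetric positive semidefinite matrices of trace $1$. Its relative boundary $\partial\mathcal S$ consists of its singular matrices. For $T\in\mathcal S$ and $r>0$, let $F_{T,r}$ be the signed distance function of the seminorm $\xi\mapsto\|T\xi\|/r$. Put
$$b_T=\max_{|v|=1}\|Tv\|>0.$$

*Choosing the scale.* We have $F_{T,r}(0)=-r/b_T$, and this is the minimum of $F_{T,r}$. Hence
$$-r/b_T\le F_{T,r}(\xi)\le|\xi|-r/b_T.\tag{4}$$
By (3), (4) and dominated convergence, $\mathbb EF_{T,r}(z)$ is jointly continuous in $(T,r)$. Formula (1) gives
$$F_{T,r'}\le F_{T,r}-(r'-r)/b_T\qquad(r'>r),$$
so this expectation is strictly decreasing in $r$. By (4), it equals $-3$ for exactly one value $r=r(T)$. Joint continuity and strict monotonicity imply that $r(T)$ is continuous.

Write $F_T=F_{T,r(T)}$, and let $G_T$ be the corresponding function $G$. Both depend continuously on $T$ at each point. For $G_T$, this follows by applying (3) to $F_T+1$.

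*Choosing $T$.* Define
$$\Gamma(T)=\mathbb E\big[\nabla F_T(z)\nabla F_T(z)^{\mathsf T}+\nabla G_T(z)\nabla G_T(z)^{\mathsf T}\big].$$
By (B) and dominated convergence, $\Gamma$ is continuous. Since $1\le\operatorname{tr}\Gamma(T)\le2$, the formula
$$\Phi(T)=\Gamma(T)/\operatorname{tr}\Gamma(T)$$
defines a continuous map $\mathcal S\to\mathcal S$. Both $F_T$ and $G_T$ are invariant under translation by $\ker T$, so
$$\ker T\subseteq\ker\Phi(T).\tag{5}$$
For $T\in\partial\mathcal S$, the whole segment from $T$ to $\Phi(T)$ therefore lies in $\partial\mathcal S$. Thus $\Phi|_{\partial\mathcal S}$ is homotopic to the identity within $\partial\mathcal S$.

Suppose $\Phi$ omitted the relative interior point $I/n$. Composing $\Phi$ with radial projection from $I/n$ would extend $\Phi|_{\partial\mathcal S}$ to a map $\mathcal S\to\partial\mathcal S$. The identity of the sphere $\partial\mathcal S$ would then be null-homotopic, which is false.

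So $\Phi(T)=I/n$ for some $T$. By (5), $T$ is invertible, and $\Gamma(T)\preceq(2/n)I$. Take $N(\xi)=\|T\xi\|/r(T)$. ∎

## 4. Splitting a motion between two endpoints

A vector $u(x-y)$ can be evenly spread and yet have a large predictable component once $x$ is known. This happens already for $u(\xi)=\xi/|\xi|$. The next lemma assigns such a component to the other endpoint.

**Lemma 2.** Let $\eta>0$, and let $u:\mathbb R^n\to\mathbb R^n$ be odd and Borel, with
$$|u|\le1,\qquad \mathbb E\,u(z)u(z)^{\mathsf T}\preceq\eta^2I.$$
Then there is a Borel map $a:\mathbb R^n\times\mathbb R^n\to\mathbb R^n$ such that, for all $\xi,\zeta,v\in\mathbb R^n$,
$$|a(\xi,\zeta)|\le1,\qquad a(\xi,\zeta)-a(\zeta,\xi)=u(\xi-\zeta),\qquad \mathbb E\langle a(\xi,y),v\rangle^2\le\eta|v|^2.$$

*Proof.* Let
$$A(\xi)=\mathbb E\,u(\xi-y)u(\xi-y)^{\mathsf T},$$
and let $P(\xi)$ be its spectral projection for the interval $(\eta,\infty)$. This is a Borel function of $\xi$. Since $P(\xi)\preceq A(\xi)/\eta$ and $\mathbb EA(x)\preceq\eta^2I$, we have
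$$\mathbb EP(y)\preceq\eta I.$$
Set
$$a(\xi,\zeta)=\tfrac12\big(I-P(\xi)+P(\zeta)\big)\,u(\xi-\zeta).$$
The symmetric matrix $\frac12(I-P(\xi)+P(\zeta))$ lies between $0$ and $I$, so $|a|\le1$. The difference identity follows because $u$ is odd.

Finally,
$$\mathbb E\langle(I-P(\xi))u(\xi-y),v\rangle^2=\big\langle A(\xi)(I-P(\xi))v,\,(I-P(\xi))v\big\rangle\le\eta|v|^2,$$
and
$$\mathbb E\langle P(y)u(\xi-y),v\rangle^2\le\mathbb E|P(y)v|^2\le\eta|v|^2.$$
The inequality $\big(\frac{\alpha+\beta}2\big)^2\le\frac{\alpha^2+\beta^2}2$ completes the proof. ∎

## 5. Stability of an edge

**Lemma 3.** Let $H:\mathbb R^n\to\mathbb R$ be convex and $1$-Lipschitz. Let $(a_k^+,a_k^-)$, $1\le k\le\ell$, be independent pairs of random vectors, jointly independent of $y$. The two vectors in a pair may be dependent. Suppose each of these $2\ell$ vectors $a$ satisfies
$$|a|\le1,\qquad\mathbb E\langle a,v\rangle^2\le\eta|v|^2\quad\text{for all }v.\tag{6}$$
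Let $Z$ be the Minkowski sum
$$Z=\sum_{k=1}^{\ell}\operatorname{conv}\{\pm a_k^+,\pm a_k^-\}.$$
Then, for every $L>0$,
$$\mathbb E\Big[\max_{w\in LZ}H(y+w)-H(y)\Big]\le4\ell L\,\eta^{2/5}e^{L^2/3}.$$

*Proof.* First consider one vector $a$ that satisfies (6) and is independent of $y$. Put
$$\Lambda_t=\exp\big(t\langle a,y\rangle-t^2|a|^2/2\big).$$
Shifting the Gaussian measure conditionally on $a$ gives
$$\mathbb E|\langle\nabla H(y+ta),a\rangle|=\mathbb E\big[|\langle\nabla H(y),a\rangle|\,\Lambda_t\big].$$
By (6), independence and $|\nabla H|\le1$,
$$\mathbb E|\langle\nabla H(y),a\rangle|^{5/2}\le\mathbb E\langle\nabla H(y),a\rangle^2\le\eta.$$
Also
$$\mathbb E\Lambda_t^{5/3}=\mathbb E\,e^{5t^2|a|^2/9}\le e^{5t^2/9}.$$
Hölder's inequality with exponents $5/2$ and $5/3$ now gives
$$\mathbb E|\langle\nabla H(y+ta),a\rangle|\le\eta^{2/5}e^{t^2/3}.$$
By Fubini's theorem, almost surely $H$ is differentiable at $y+ta$ for almost every $t$. Integrating over $0\le t\le L$ yields
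$$\mathbb E|H(y+La)-H(y)|\le L\eta^{2/5}e^{L^2/3}.\tag{7}$$

Now let $Z_k$ be the sum of the first $k$ summands of $Z$, with $Z_0=\{0\}$, and put
$$H_k(\xi)=\max_{w\in LZ_k}H(\xi+w).$$
Each $H_k$ is convex and $1$-Lipschitz. By convexity,
$$H_k(y)=\max\big\{H_{k-1}(y+La):a\in\{\pm a_k^+,\pm a_k^-\}\big\}.$$
Condition on the first $k-1$ pairs, and apply (7) to $H_{k-1}$ and each of these four vectors. This gives
$$\mathbb E[H_k(y)-H_{k-1}(y)]\le4L\eta^{2/5}e^{L^2/3}.$$
Summing over $k$ proves the lemma. ∎

The next lemma is deterministic. It shows that stability of $F$ and $G$ at a point lets us move that point to either side of the unit sphere, in spite of perturbations.

**Lemma 4.** Let $D\ge1$, $\varepsilon=1/(20D)$ and $W=-W\subseteq\mathbb R^n$. Suppose that $|\nabla F(\zeta)|=1$, that
$$F(\zeta)\ge1-D,\qquad G(\zeta)\le D,\tag{8}$$
and that
$$H(\zeta+w)\le H(\zeta)+\varepsilon\qquad\text{for all }w\in W,\ H\in\{F,G\}.\tag{9}$$
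Then, for every $w\in W$,
$$F\big(\zeta+D\nabla F(\zeta)+w\big)\ge\tfrac12,\qquad F\big(\pi(\zeta)+w\big)\le-\tfrac12.$$

*Proof.* Apply convexity and (9) to both $w$ and $-w$. This gives
$$|\langle\nabla H(\zeta),w\rangle|\le\varepsilon\qquad(H=F,G).$$
By convexity again,
$$F\big(\zeta+D\nabla F(\zeta)+w\big)\ge F(\zeta)+D-\varepsilon\ge\tfrac12.$$

For the second inequality, put
$$d=\zeta-\pi(\zeta),\qquad d'=\zeta+w-\pi(\zeta+w).$$
Then $d'-d=\pi(\zeta)+w-\pi(\zeta+w)$, so
$$G(\pi(\zeta)+w)\le|d'-d|.$$
The nearest-point property gives $\langle d,\pi(\zeta+w)-\pi(\zeta)\rangle\le0$. Together with (2), this implies
$$\langle d,d'-d\rangle\ge\langle d,w\rangle\ge-D\varepsilon.$$
By (8) and (9), $|d|\le D$ and $|d'|\le|d|+\varepsilon$. Therefore
$$|d'-d|^2=|d'|^2-|d|^2-2\langle d,d'-d\rangle\le4D\varepsilon+\varepsilon^2<\tfrac14.$$
The conclusion follows from $F\le G-1$. ∎

## 6. Proof of the theorem

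Represent $X$ as $(\mathbb R^n,N)$ using Lemma 1. Set
$$M=\lfloor n^{1/24}\rfloor,\qquad\eta=\sqrt{2/n},\qquad D=8+\sqrt{2\log(4M)},\qquad\varepsilon=\frac1{20D}.$$
Every requirement below that $n$ be large is independent of the norm.

### Step 1. The random points and their motions

The vector fields
$$u^+=\nabla F,\qquad u^-=-\min\{G/D,1\}\,\nabla G$$
satisfy the hypotheses of Lemma 2, by Lemma 1. Let $a^+$ and $a^-$ be the resulting maps.

Take independent standard Gaussian vectors $q_1,\dots,q_M$. For $i\ne j$, define
$$z_{ij}=q_i-q_j,\qquad a_{ij}^\pm=a^\pm(q_i,q_j),$$
$$Z_{ij}=\sum_{k\ne i,j}\operatorname{conv}\{\pm a_{ik}^+,\pm a_{ik}^-\},\qquad W_{ij}=D(Z_{ij}+Z_{ji}).$$
The symmetric set $W_{ij}$ will contain every disturbance of the edge $ij$ caused by the other edges. Almost surely, $|\nabla F(z_{ij})|=1$ for all $i\ne j$.

### Step 2. Most vertices are good

By (A), both $F(z)$ and $G(z)$ have variance at most $2$. Since $\mathbb EF(z)=-3$, Chebyshev's inequality gives
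$$\mathbb P(G(z)=0)=\mathbb P(F(z)\le-1)\ge\tfrac12.$$
Hence $\frac12(\mathbb EG(z))^2\le\operatorname{Var}G(z)\le2$, and so $\mathbb EG(z)\le2$.

Define the $1$-Lipschitz functions
$$f(\xi)=\mathbb EF(\xi-y),\qquad g(\xi)=\mathbb EG(\xi-y).$$
Call a vertex $i$ *good* if
$$f(q_i)\ge-7,\qquad g(q_i)\le6,\qquad|q_i|\le4\sqrt n.$$
Each of the first two conditions fails with probability at most $1/16$, by (A) and Chebyshev's inequality. The same holds for the third, by Markov's inequality for $|q_i|^2$. So each vertex is good with probability at least $3/4$.

### Step 3. Few pairs are bad

Call a pair $i<j$ *bad* if both vertices are good, but (8) or (9) fails for $\zeta=z_{ij}$ and $W=W_{ij}$. We show that each pair is bad with probability at most $1/M$.

Condition on a good value of $q_i$. If (8) fails, then
$$F(z_{ij})-f(q_i)<-(D-8)\qquad\text{or}\qquad G(z_{ij})-g(q_i)>D-8.$$
By (A), applied in the variable $q_j$, this has probability at most
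$$2e^{-(D-8)^2/2}=\frac1{2M}.\tag{10}$$

We bound the probability that (9) fails without conditioning on goodness. For $H\in\{F,G\}$, put
$$\Delta_H=\max_{w\in W_{ij}}H(z_{ij}+w)-H(z_{ij})\ge0.$$
By convexity,
$$\Delta_H\le\frac12\Big[\max_{w\in2DZ_{ij}}H(z_{ij}+w)-H(z_{ij})\Big]+\frac12\Big[\max_{w\in2DZ_{ji}}H(z_{ij}+w)-H(z_{ij})\Big].$$

For the first bracket, condition on $q_i$. The pairs $(a_{ik}^+,a_{ik}^-)$ with $k\ne i,j$ are then independent, and jointly independent of $q_j$. They satisfy (6) by Lemma 2. Since $Z_{ij}$ is symmetric, Lemma 3 applies with the function $\xi\mapsto H(q_i-\xi)$, the Gaussian vector $q_j$, and $L=2D$.

For the second bracket, condition on $q_j$ and argue in the same way with $\xi\mapsto H(\xi-q_j)$. Together these give
$$\mathbb E\Delta_H\le8MD\,\eta^{2/5}e^{4D^2/3}.$$
By Markov's inequality for $H=F$ and $H=G$, condition (9) fails with probability at most
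$$320\,MD^2\eta^{2/5}e^{4D^2/3}.$$
Now $\eta\le\sqrt2\,M^{-12}$ and $D^2=(2+o(1))\log M$. This probability is therefore at most
$$M^{\,1-24/5+8/3+o(1)}=M^{-17/15+o(1)}\le\frac1{2M}$$
for large $n$. With (10), this proves the claim.

### Step 4. Deleting the bad pairs

The expected number of good vertices minus the expected number of bad pairs is at least
$$\frac{3M}4-\binom M2\frac1M\ge\frac M4.$$
Fix an outcome for which the difference is at least $M/4$ and all $|\nabla F(z_{ij})|$ equal $1$. From the good vertices, delete one endpoint of each bad pair.

For large $n$, at least $M/4\ge n^{1/24}/5$ vertices remain. We may therefore choose $m$ of them and relabel them $1,\dots,m$. For every $1\le i<j\le m$, Lemma 4 applies with $\zeta=z_{ij}$ and $W=W_{ij}$.

### Step 5. Making the distances exact

Take one parameter $s_{ij}=s_{ji}\in[0,1]$ for each pair of distinct vertices in $\{1,\dots,m\}$. Define
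$$p_i(s)=q_i+D\sum_{k\le m,\ k\ne i}\big(s_{ik}a_{ik}^++(1-s_{ik})a_{ik}^-\big).$$
These points depend affinely on $s$. For large $n$,
$$|p_i(s)|\le4\sqrt n+DM\le5\sqrt n.\tag{11}$$
The difference identity in Lemma 2 gives
$$p_i(s)-p_j(s)=z_{ij}+D\big(s_{ij}u^+(z_{ij})+(1-s_{ij})u^-(z_{ij})\big)+w_{ij}(s),$$
where $w_{ij}(s)\in W_{ij}$. Here we use that each summand of $Z_{ij}$ and $Z_{ji}$ is convex and symmetric, and so contains $0$.

Since $G(z_{ij})\le D$, formula (2) gives $z_{ij}+Du^-(z_{ij})=\pi(z_{ij})$. Lemma 4 therefore shows that, whatever the values of the other parameters,
$$s_{ij}=0\ \Longrightarrow\ F(p_i-p_j)\le-\tfrac12,\qquad\qquad s_{ij}=1\ \Longrightarrow\ F(p_i-p_j)\ge\tfrac12.$$

In the first case, $N(p_i-p_j)<1\le t_{ij}$.

In the second case, put $\delta=1/(20\sqrt n)$. By (11), $\delta|p_i-p_j|\le\frac12$. Since $F$ is $1$-Lipschitz, $F((1-\delta)(p_i-p_j))\ge0$. Hence
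$$N(p_i-p_j)\ge\frac1{1-\delta}\ge1+\delta\ge t_{ij}.$$

The continuous functions
$$\psi_{ij}(s)=N(p_i(s)-p_j(s))-t_{ij}$$
thus satisfy the hypotheses of (C). At a common zero, the points $p_1,\dots,p_m$ have exactly the prescribed distances. Taking $m=\lceil n^{1/24}/5\rceil$ and all $t_{ij}=1$ gives $e(X)\ge n^{1/24}/5$. ∎

## References

1. N. Alon and V. D. Milman, *Embedding of $\ell_\infty^k$ in finite-dimensional Banach spaces*, Israel J. Math. 45 (1983), 265–280.
2. S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.
3. P. Brass, *On equilateral simplices in normed spaces*, Beiträge Algebra Geom. 40 (1999), 303–307.
4. B. V. Dekster, *Simplexes with prescribed edge lengths in Minkowski and Banach spaces*, Acta Math. Hungar. 86 (2000), 343–358.
5. S. Dewar, E. Kastis, D. Kitson and W. Sims, *Edge-length preserving embeddings of graphs between normed spaces*, arXiv preprint, May 2024.
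6. B. Klartag and S. Moshe, *A polynomial bound in Dvoretzky's theorem*, arXiv:2610.03204.
7. T. Kobos, *Equilateral dimension of some classes of normed spaces*, arXiv:1305.6288.
8. W. Kulpa, *The Poincaré–Miranda theorem*, Amer. Math. Monthly 104 (1997), 545–550.
9. V. V. Makeev, *Equilateral simplices in normed 4-space*, J. Math. Sci. 140 (2007), 548–550.
10. G. Paouris, K. Tikhomirov and P. Valettas, *Hypercontractivity and lower deviation estimates in normed spaces*, Ann. Probab. 50 (2022).
11. C. M. Petty, *Equilateral sets in Minkowski spaces*, Proc. Amer. Math. Soc. 29 (1971), 369–374.
12. R. T. Rockafellar, *Convex Analysis*, Princeton University Press, 1970.
13. K. J. Swanepoel, *Combinatorial distance geometry in normed spaces*, arXiv:1702.00066.
14. K. J. Swanepoel and R. Villa, *A lower bound for the equilateral number of normed spaces*, Proc. Amer. Math. Soc. 136 (2008), 127–131.
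15. K. Yang, *Petty's equilateral-set conjecture in dimension five*, arXiv:2610.39967.
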